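\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\L{\mathbb L}
\def\bP{\mathbf P}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cS{\mathcal S}
\def\sF{\mathsf F}
\def\sY{\mathsf Y}
\def\sO{\mathsf O}
\def\sC{\mathsf C}
\def\eps{\varepsilon}

\begin{document}

\title[THE LIFETIME OF A CROSSING]{SUB-EXPONENTIAL BOUNDS FOR THE LIFETIME OF A CROSSING IN
DYNAMICAL PERCOLATION.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the tail exponent of the lifetime of a crossing in critical dynamical percolation on the
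triangular lattice. In the time unit of the scaling limit, and uniformly in the mesh,
$$\P\left(\text{a given quad is crossed at all times in } [0,t]\right)
=\exp\left(-t^{2/3+o(1)}\right).$$
This answers a question of Hammond, Mossel and Pete and confirms a prediction of Pete. The upper
bound holds for any fixed deviation of the time average of the crossing indicator. It comes from
an estimate on the Feynman-Kac semi-group and a functional inequality for crossing events.
\end{abstract}

\maketitle

\section{\bf Introduction, framework and main results.}\label{intro}

Let each site of the triangular lattice be open ($1$) or closed ($0$), and resample the sites
independently, at rate one, with a fair coin. The resulting Markov process $(X_s)$ is critical
dynamical percolation \cite{HPS}. Its semi-group $(P_s)$ is symmetric for the uniform measure
$\mu$. We write $L$ for its generator and
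$$\cE(u)=-\langle Lu,u\rangle_\mu=\sum_x\int {\rm Var}_x(u)\,d\mu$$
for its Dirichlet form. Only finitely many sites will matter at a time, so that we always deal
with finite Markov chains.

Fix a quad $Q$, that is, a piecewise smooth Jordan domain with two disjoint marked boundary arcs.
Let $V_n$ be the indicator of an open crossing of $nQ$ between these arcs. If $\alpha_4(n)$ is the
probability of four alternating arms from the origin to distance $n$, the natural time unit is
$$\tau(n)=\frac1{n^2\alpha_4(n)}=n^{-3/4+o(1)} .$$
It is the unit in which crossings decorrelate \cite{GPS1} and in which the process has a scaling
limit \cite{GPS2}. We are interested in
$$G_n(t)=\P_\mu\left(V_n(X_s)=1\ \text{ for all } 0\le s\le t\tau(n)\right).$$

Hammond, Mossel and Pete \cite{HMP} proved that, in the limit $n\to\infty$, this quantity lies
between $e^{-Ct}$ and $C_kt^{-k}$ for $t\ge1$ and every $k$, and asked for its true decay. The
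question is taken up in Pete's appendix to \cite{AS}, which records the prediction
$\exp(-t^{2/3+o(1)})$, based on a non rigorous renormalisation argument. The same appendix shows
that near-critical percolation has a different tail, with exponent $4/3$. To our knowledge neither
a stretched exponential upper bound nor a stretched exponential lower bound was known for $G_n$.
We prove the prediction.

\begin{theorem}\label{main}
Let $\eps>0$ and $a>0$. There exists $t_0=t_0(Q,\eps,a)$ such that, for all $t\ge t_0$ and all $n$
for which $T:=t\tau(n)\le1$,
\begin{equation}\label{dev}
\P_\mu\left(\left|\frac1T\int_0^TV_n(X_s)\,ds-\mu(V_n)\right|\ge a\right)\le
\exp\left(-t^{2/3-\eps}\right)
\end{equation}
and
\begin{equation}\label{tail}
\exp\left(-t^{2/3+\eps}\right)\le G_n(t)\le\exp\left(-t^{2/3-\eps}\right).
\end{equation}
\end{theorem}

For the upper bounds we follow the method of Cattiaux and Guillin \cite{CG}. It starts from Wu's
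inequality \cite{Wu} for the Feynman-Kac semi-group $P_T^W=e^{T(L+W)}$,
\begin{equation}\label{wu}
\log\|P_T^W\|_{\L^2(\mu)}\le T\Lambda(W),\qquad \Lambda(W)=\sup_\nu\,\{\nu(W)-I(\nu)\},
\end{equation}
where $\nu$ runs over probability measures and $I(\nu)=\cE(\sqrt{d\nu/d\mu})$. One then bounds the
supremum by means of a functional inequality.

Two things have to be changed here. First, the Poincar\'e inequality for $\mu$ only gives an
exponent of order $T$, which goes to $0$ with the mesh. Second, \eqref{wu} itself is too weak.
Indeed, for large $\lambda$ the product measure $\nu$ with density $\frac12+\lambda\tau(n)$ makes
the crossing very likely, while $TI(\nu)\asymp t\lambda^2n^2\tau(n)^3\to0$. This measure is ruled
out by its relative entropy $H(\nu)=\int\log(d\nu/d\mu)\,d\nu$. We therefore set
$$J_T(\nu)=H(\nu)+T\,I(\nu).$$
To make the entropy appear we take the $\L^p$ form of \eqref{wu} (see \cite[Section 4]{CG}) and
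let the exponent move, as Gross does in \cite{Gr}, but downwards.

\begin{proposition}\label{FK}
For every $W$ and $T>0$,
$$\log\E_\mu\exp\left(\int_0^TW(X_s)\,ds\right)\le
\sup_\nu\left\{T\nu(W)-\tfrac12J_T(\nu)\right\}.$$
\end{proposition}

\begin{proof}
Let $g_s=P_s^W1$, $1/p=\frac14+\frac s{2T}$ and $\nu_s=g_s^p\mu/\mu(g_s^p)$. Differentiation gives
$$\frac d{ds}\log\|g_s\|_p=\nu_s(W)+\frac{\langle g_s^{p-1},Lg_s\rangle_\mu}{\mu(g_s^p)}
-\frac{H(\nu_s)}{2T}.$$
By the Stroock-Varopoulos inequality
$(y^{p-1}-z^{p-1})(y-z)\ge\frac{4(p-1)}{p^2}(y^{p/2}-z^{p/2})^2$, the middle term is at most
$-\frac34I(\nu_s)$. Integrate over $[0,T]$ and use $\mu(g_T)\le\|g_T\|_{4/3}$.
\end{proof}

Most of the work lies in the following functional inequality, which is close in form to the
transport-information inequalities of \cite{GLWY}.

\begin{theorem}\label{FI}
Let $\eps>0$ and $a>0$. For $t$ large enough, all $n$ with $T=t\tau(n)\le1$, and all $\nu$,
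$$|\nu(V_n)-\mu(V_n)|\le a\,\max\left(1,\frac{J_T(\nu)}{t^{2/3-\eps}}\right).$$
\end{theorem}

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}]
Apply Theorem \ref{FI} with $a/2$ and $\eps/2$. Put $J=t^{2/3-\eps/2}$ and
$W=\pm\frac J{aT}(V_n-\mu(V_n))$. The supremum in Proposition \ref{FK} is then at most $J/2$. By
Markov's inequality the probability in \eqref{dev} is at most $2e^{-J/2}$. This proves
\eqref{dev}, and also the upper bound in \eqref{tail}, since $\mu(V_n)$ stays away from $1$.
\end{proof}

The remaining sections answer the following questions in turn.
\begin{itemize}
\item How many small squares can be modified in a product measure without changing its large
scale connectivity?
\item Can every $\nu$ with small $J_T(\nu)$ be reached from $\mu$ by such modifications? This
will give Theorem \ref{FI}.
\item Which change of measure keeps a crossing alive at cost $t^{2/3+o(1)}$?
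\item What is the decay when $T\ge1$?
\end{itemize}

\section{\bf Arm events and perturbations of product measures}\label{arms}

\subsection{\bf Notation and known estimates.}

After a linear change of coordinates the sites are the points of $\Z^2$, and one diagonal is added
to each face. We use the sup norm, the squares $B(x,r)=\{|y-x|\le r\}$ and the annuli
$A(x;r,R)=\{r\le|y-x|\le R\}$. A half annulus $A^+$ is the part of an annulus lying on one side of
a horizontal or vertical line through its centre. Events are identified with their indicators, and
$\omega\vee\cD$ is the configuration $\omega$ with all sites of $\cD$ opened.

A \emph{domain} $D$ is an annulus or a half annulus, whose marked parts are its inner and outer
boundaries, or a quad bounded by horizontal and vertical lattice segments. Paths in $D$ use only
edges contained in $D$. A \emph{crossing} is a monochromatic path joining the two marked parts,
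and a \emph{crossing cluster} is a cluster of $D$ containing one. We consider the events
\begin{itemize}
\item $\sO(D)$, resp. $\sC(D)$: there is an open, resp. closed, crossing;
\item $\sY(D)$: there are an open crossing and two disjoint closed crossings;
\item $\sF(D)$: there are two distinct crossing clusters of the same colour.
\end{itemize}
Thus $\sF$ means four alternating arms in an annulus, and three in a half annulus. We use the
following published results, in which the annuli have radii $1\le r\le R$.

\smallskip
{\bf (P1)} (Smirnov-Werner \cite{SW}, with quasi-multiplicativity, see \cite{No}.) For each
$\eps>0$ there is $C$ such that
$$\mu(\sF(A))\le C(r/R)^{\frac54-\eps},\quad\mu(\sF(A^+))\le C(r/R)^{2-\eps},\quad
\mu(\sY(A))\le C(r/R)^{\frac23-\eps},$$
$$C^{-1}(R/r)^{\frac34-\eps}\le\tau(r)/\tau(R)\le C(R/r)^{\frac34+\eps}.$$
In particular $t\tau(n)\le1$ forces $n\ge t^{4/3-o(1)}$.

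{\bf (P2)} (Super-quadratic decay of the dynamical four-arm probability, Tassion-Vanneuville
\cite{TV}; see also \cite{GPS1}.) There are $c_0>0$ and $C$ such that for $s\ge\tau(r)$
$$\P_\mu\left(X_0\in\sF(A),\ X_s\in\sF(A)\right)\le C(r/R)^{2+c_0}.$$

{\bf (P3)} (Kesten \cite{Ke}, Nolin \cite{No}.) Fix $\lambda$. Consider the product measures whose
parameters, possibly site dependent, lie in $[\frac14,\frac34]$ and within $\lambda\tau(\ell)$ of
$\frac12$. Uniformly in these measures and in $\ell$, the Russo-Seymour-Welsh (RSW) bounds hold
for both colours up to scale $\ell$, and $\sF(A(x;1,r))$ has probability at most $C\alpha_4(r)$
for $r\le\ell$.

{\bf (P4)} (Same references.) For each $\eps_0>0$ there is $\lambda\ge1$ such that, for large
$\ell$ and at density $\frac12+\lambda\tau(\ell)$, a $2\ell\times\ell$ rectangle has an open
crossing in the long direction with probability at least $1-\eps_0$.

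\smallskip
We also use two standard consequences of RSW. One is $\mu(\sO(A))\le C(r/R)^{c_0}$, after
decreasing $c_0$ if needed. The other is the \emph{continuity of crossings} (see \cite{SS}): if a
quad of given shape and size $\ell$ is perturbed by at most $\eta\ell$, its crossing event changes
with a probability which goes to $0$ with $\eta$, uniformly in large $\ell$.

\subsection{\bf Test events.}

Let $0<\delta\le1/20$, and put
$$\alpha=\tfrac54-\delta,\qquad\beta=\tfrac35,\qquad\kappa=\min(\tfrac1{10},\tfrac{c_0}4).$$
Given an integer $K\ge16$, a \emph{scale} is a power of $K$. The \emph{standard} annuli of scale
$m$ are the $A(z;4m,Km)$ with $z\in m\Z^2$. We fix $K$ so large that these annuli and their halves
satisfy
\begin{equation}\label{K1}
\begin{gathered}
\mu(\sF(A))\le\tfrac12K^{-\alpha},\qquad\mu(\sF(A^+))\le\tfrac12K^{-\alpha},\\
\mu(\sY(A))\le\tfrac12K^{-\beta},\qquad\mu(\sO(A))\le\tfrac12K^{-2\kappa},
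\end{gathered}
\end{equation}
and, by (P2) and symmetry of the semi-group,
\begin{equation}\label{K2}
\|P_s\sF(A)\|_{\L^2(\mu)}\le K^{-1-\kappa}\qquad\text{for } s\ge\tau(4m).
\end{equation}
Let $\delta_0=K^{-2}/4$. Let $m_*$ be a scale, and let $\Pi$ be a quad made of a bounded number of
squares of the grid $m_*\Z^2$, whose marked arcs end at grid points. Constants may depend on $K$
and on this number, but not on $m_*$.

\begin{definition}
The \emph{test events} are $\sC(\Pi)$, which has scale $m_*$, and the events $\sF(A)$, $\sF(A^+)$,
$\sY(A)$, $\sO(A)$, where $A$ is a standard annulus of scale $m\le m_*$ centred within distance
$2K(2m_*-m)$ of $\Pi$.
\end{definition}

At most $C(m_*/r)^2$ test events have scale $\ge r$. The \emph{corners} of a domain are its
vertices and the endpoints of its marked parts. A set $B$ is \emph{pivotal} for an event if some
change of the configuration in $B$ changes the occurrence of the event. The next lemma says that
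pivotality for a test event is controlled by smaller test events.

\begin{lemma}\label{piv}
Let $g$ be a test event with domain $D$ and scale $m$. Let $1\le r\le m$ and let $B=B(x,r)$ meet
$D$. Denote by $w_1\le w_2$ the distances from $x$ to $\partial D$ and to the set of corners, both
truncated to $[r,m]$. To all scales $\ell\in[r,m]$, except a bounded number, one can attach a test
event $g_\ell$ of scale $\ell<m$ so that:
\begin{enumerate}
\item $g_\ell$ depends only on the shell $\{2\ell<|y-x|\le2K\ell\}$;
\item $g_\ell$ is of type $\sF(A)$ if $\ell<w_1$, of type $\sF(A^+)$ if $w_1\le\ell<w_2$, and of
type $\sO(A)$ if $\ell\ge w_2$;
\item if $B$ is pivotal for $g$, at most one $g_\ell$ fails.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_1\le d_2$ be the distances before truncation, and let $r\le\ell\le m/K^2$. We choose a point
$z$ nearest to $x$ in $\ell\Z^2$ if $K^2\ell\le d_1$, in $\ell\Z^2\cap\partial D$ if
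$d_1\le\ell\le d_2/K^2$, and among the corners if $d_2\le\ell$. All other scales are dropped. With
$A=A(z;4\ell,K\ell)$, the set $A\cap D$ is respectively $A$, a half annulus, or a sector, and we
take $g_\ell=\sF(A)$, $\sF(A\cap D)$, or $\sO(A)$. Since $z\in D$ and $|z-x|\le3\ell/2$, these are
test events satisfying (1) and (2), and $B$ lies strictly inside the inner square of $A$.

Suppose that $g_\ell$ fails. We claim that for each colour $A\cap D$ has at most one crossing
cluster, and that such a cluster touches every marked part of $D$ which meets $B(z,K\ell)$. In the
first case this is clear. In the second case the two straight sides lie in the same marked part or
in none. A crossing cluster touching neither side would be flanked by two crossings of the other
colour and would separate them, so that $g_\ell$ would hold. In the third case there is no open
crossing, so a closed path joins the two sides of the sector, and it meets every closed crossing.

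Now take a monochromatic path in $D$ which starts outside $B(z,K\ell)$ and visits $B$. If it ends
outside $B(z,K\ell)$, it can be rerouted through the crossing cluster so as to avoid $B$. If it
ends on a marked part inside $B(z,K\ell)$, it can be led to the same marked part through this
cluster. Every crossing cluster of $D$ leaves $B(z,K\ell)$. Hence the numbers of open and of closed
crossing clusters of $D$ do not depend on the configuration in $B$. This proves (3), with no
failure at all, for the events $\sO$, $\sC$ and $\sF$.

By Menger's theorem there are two disjoint closed crossings if and only if
$\omega\vee\{y\}\in\sC(D)$ for all $y$. If $B$ is pivotal for this property, it is pivotal for
$\sC(D)$ in some $\omega\vee\{y\}$. As $y$ lies in at most one shell, (3) follows for $\sY$.
\end{proof}

The shells are disjoint. For a product measure $\bP$, the probability that $B$ is pivotal is thus
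at most $\sum_{\ell'}\prod_{\ell\ne\ell'}\bP(g_\ell)$, or $1$ if no scale is left. If the three
types of events in (2) have probabilities at most $K^{-a_1}$, $K^{-a_2}$, $K^{-a_3}$, with
$a_i\in[0,2]$, we get
\begin{equation}\label{pivbound}
\bP(B\text{ is pivotal for }g)\le C\log\frac{2m}r\,
\Big(\frac r{w_1}\Big)^{a_1}\Big(\frac{w_1}{w_2}\Big)^{a_2}\Big(\frac{w_2}m\Big)^{a_3}.
\end{equation}
If $\bP$ has independent random parameters, the factors $\bP(g_\ell)$ are independent. The same
implication then holds with $\L^p$ norms in the hypothesis and in the conclusion.

\subsection{\bf Two stability results.}

The first one concerns conditional probabilities. Bounding their fluctuations by squared pivotal
probabilities is an idea used for Voronoi percolation in \cite{AGMT}.

\begin{proposition}\label{mom}
Let $\xi$ be a configuration with independent coordinates, let $\zeta$ be obtained by running the
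dynamics from $\xi$ for a fixed time, and let $\cD$ be a deterministic set. Let $p\ge2$ and
$r\ge1$. Assume that, when $\bP$ is the law given $\xi$ of $\zeta$ or of $\zeta\vee\cD$, the test
events of scale $\ge r$ satisfy
\begin{equation}\label{hyp}
\|\bP(\sF(A))\|_p\le K^{-1-\kappa},\quad\|\bP(\sF(A^+))\|_p\le K^{-\frac12-\kappa},\quad
\|\bP(\sO(A))\|_p\le K^{-\kappa}.
\end{equation}
Then for each test event $g$ of scale $m\ge r$, both $Z=\E[g(\zeta)\,|\,\xi]$ and
$Z=\P(g(\zeta\vee\cD)\ne g(\zeta)\,|\,\xi)$ satisfy
$$\|Z-\E Z\|_p\le C_p\,(r/m)^{\kappa/2}.$$
Condition \eqref{hyp} holds as soon as $\E|\bP(g)-\mu(g)|\le\delta_0^p$ for all test events of
scale $\ge r$.
\end{proposition}

\begin{proof}
Cut the plane into squares of side $\lfloor r\rfloor$. Changing $\xi$ in one of them changes $Z$ by
at most the sum of its two conditional probabilities of being pivotal, in $\zeta$ and in
$\zeta\vee\cD$. Reveal the squares one by one. By Burkholder's and Minkowski's inequalities,
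$\|Z-\E Z\|_p^2$ is at most $C_p$ times the sum of the squared $\L^p$ norms of these
probabilities.

At most $Cw_1w_2/r^2$ squares have $(w_1,w_2)$ in a given dyadic class. By \eqref{pivbound} such a
class contributes at most
$$C\,\frac{w_1w_2}{r^2}\,\log^2\frac{2m}r\,\Big(\frac r{w_1}\Big)^{2+2\kappa}
\Big(\frac{w_1}{w_2}\Big)^{1+2\kappa}\Big(\frac{w_2}m\Big)^{2\kappa}
=C\log^2\frac{2m}r\,\Big(\frac rm\Big)^{2\kappa},$$
and there are $O(\log^2(2m/r))$ classes. The last assertion follows from \eqref{K1}, since its
assumption gives $\|\bP(g)\|_p\le\mu(g)+\delta_0$.
\end{proof}

The second result says that a sparse set of dimension $\alpha<5/4$ is invisible, wherever it is
placed. Its proof is an induction on scales in the spirit of \cite{Ke}.

\begin{proposition}\label{dilute}
Let $1\le r\le m_*$ and $M\ge1$. Let $\cS$ be a finite family of squares of radius at most $r$,
called holes. Assume that for all $w\ge rM$, every square of radius $w$ contains at most
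$k_1(w/(rM))^\alpha$ of their centres. Let $\bP$ be a product measure with
$\bP(g)\le\mu(g)+\delta_0$ for all test events of scale $\ge r$.

There is a constant $C_1=C_1(k_1)$ such that, if
$\Delta:=C_1M^{-\kappa/2}\log(2m_*/r)\le\delta_0$, then
$$\bP\left(g(\omega\vee\cS)\ne g(\omega)\right)\le\Delta$$
for all test events $g$ of scale $\ge r\sqrt M$.
\end{proposition}

\begin{proof}
We prove the bound for all subfamilies of $\cS$ at once, by induction on the scale $m$ of $g$. Open
the holes one at a time. It suffices to sum, over the holes meeting the domain $D$ of $g$, the
probability that a hole is pivotal once the preceding ones have been opened. All these
intermediate laws are product measures. Put $r'=r\sqrt M$.

Let $r'\le m\le rM$. Only boundedly many holes lie within distance $m$ of $D$, and each meets at
most two shells of Lemma \ref{piv}. Discard these shells. On the others the law is $\bP$, so
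\eqref{pivbound} holds with $a_1=a_2=a_3=\kappa$ and a larger constant. The sum is at most
$C\log(2m/r)(r/m)^\kappa\le C\log(2m/r)M^{-\kappa/2}$.

Let $m>rM$. By induction, under each intermediate law the test events $g'$ with scale in $[r',m)$
have probability at most $\mu(g')+2\delta_0$. By \eqref{K1} we may apply \eqref{pivbound} to the
square of radius $r'$ around a hole, with $a_1=a_2=\alpha$ and $a_3=\kappa$. Group the holes
according to the dyadic size $w\in[r',m]$ of $w_2$. The sum is at most
$$C\log\frac{2m}r\sum_w\left(1+\Big(\frac w{rM}\Big)^\alpha\right)\Big(\frac{r'}w\Big)^\alpha
\Big(\frac wm\Big)^\kappa\le C\log\frac{2m}r\left(\Big(\frac{r'}m\Big)^\kappa+M^{-\alpha/2}\right).$$
Here $r'/m\le M^{-1/2}$, and the constants do not depend on $C_1$. This closes the induction.
\end{proof}

\section{\bf A functional inequality for crossing events}\label{secFI}

\subsection{\bf Undoing the noise.}

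For $s\in(0,\infty]$ we turn a sample of $\nu P_s$ into a sample of $\nu$ by redrawing few cells,
with the convention $\nu P_\infty=\mu$. For $s=\infty$ the construction is a variant of Marton's
coupling \cite{Ma}. Write $d^2(\nu,\nu')=\sum_\omega(\sqrt{\nu(\omega)}-\sqrt{\nu'(\omega)})^2$ for
the squared Hellinger distance.

\begin{lemma}\label{coupling}
Let $b_1,\dots,b_q$ be a partition of the sites into cells. Starting from a sample of $\nu P_s$,
one can visit the cells in order, mark $b_j$ with a probability $h_j$ depending on the current
configuration, and modify it only if it is marked, so that the final law is $\nu$ and
$$\sum_j\E h_j^2\le8s\,I(\nu)\quad\text{if } s<\infty,\qquad
\sum_j\E h_j^2\le4H(\nu)\quad\text{if } s=\infty .$$
Moreover $d^2(\nu,\nu P_s)\le2sI(\nu)$.
\end{lemma}

\begin{proof}
Let $P_s^b$ and $\cE_b$ be the semi-group and the form restricted to the sites of $b$. Put
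$\nu_j=\nu\prod_{l>j}P_s^{b_l}$, so that $\nu_0=\nu P_s$ and $\nu_q=\nu$. The laws $\nu_j$ and
$\nu_{j-1}=\nu_jP_s^{b_j}$ have the same marginal off $b_j$. Take $h_j=(1-\nu_j/\nu_{j-1})_+$. If
$b_j$ is marked, redraw it, given the other cells, with weights $(\nu_j-\nu_{j-1})_+$. This changes
$\nu_{j-1}$ into $\nu_j$. From $(1-y)_+\le2(1-\sqrt y)_+$ we get
$\E h_j^2\le4d^2(\nu_{j-1},\nu_j)$.

If $s=\infty$, bound $d^2(\nu_{j-1},\nu_j)$ by the entropy of $\nu_j$ relative to $\nu_{j-1}$.
These entropies add up to $H(\nu)$. If $s<\infty$, write $\nu=u^2\mu$ and $\nu_j=v^2\mu$ with
$u,v\ge0$. Since $\sqrt{P_s^{b_j}(v^2)}\ge P_s^{b_j}v$,
$$d^2(\nu_{j-1},\nu_j)\le2\langle v,v-P_s^{b_j}v\rangle_\mu\le2s\,\cE_{b_j}(v)\le2s\,\cE_{b_j}(u).$$
The last step uses the convexity of $f\mapsto\cE_{b_j}(\sqrt f)$, as $v^2$ is an average of copies
of $u^2$ with sites flipped outside $b_j$. It remains to sum over $j$. The last assertion is the
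case $q=1$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{FI}.}

We may take $\eps<2/3$. Since $J_T$ is convex and vanishes at $\mu$, mixing $\nu$ with $\mu$
reduces the problem to the case
$$J_T(\nu)\le t^{2/3-\eps}.$$
We prove $\nu(V_n)\le\mu(V_n)+a$. The opposite bound follows by exchanging the colours and the two
pairs of arcs of $Q$. All limits below are taken as $t\to\infty$, uniformly in $n$ and $\nu$.

Choose an integer $k$ such that $\delta=\frac2{3(k+1)}\le\min(\frac1{20},\frac\eps6)$, and the
corresponding $K$. By duality and continuity of crossings there are $\eta>0$, a scale $m_*\asymp n$
and a polygon $\Pi_0$ as in Section \ref{arms} such that
\begin{equation}\label{poly}
\mu(\sC(\Pi_0))\ge1-\mu(V_n)-a/2,\qquad\sC(\Pi_0+U)\subset\{V_n=0\}
\end{equation}
for all $U\in\Z^2$ with $|U|\le\eta n$. We work in a box of size $Cn$ which contains all the
domains used below, extending $\nu$ by independent fair bits if necessary.

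The marked cells of Lemma \ref{coupling} depend on the configuration and could well be pivotal.
Proposition \ref{dilute} applies to them only if fresh noise comes after they are chosen. We
therefore alternate modifications with weaker and weaker noises.

\medskip
{\bf Step 1. The construction.} Let $M=\lceil t^{\delta^2}\rceil$ and
$$s_i=Tt^{-i\delta},\qquad r_i=\left\lceil n\,t^{-\frac43(1-(i+2)\delta)}\right\rceil,\qquad
H_i=t^{\frac23-\eps-i\delta}.$$
By (P1), for large $t$ and $0\le i\le k$,
\begin{equation}\label{scales}
r_0\ge M^3,\quad r_{i+1}\ge r_iM^2,\quad r_kM\le m_*,\quad
\tau(m)\le s_{i+1}\ \text{ for } m\ge r_i/M^3 .
\end{equation}
The \emph{cells of level} $i$ are the squares of side $r_i$ of a fixed grid.

Start with $\zeta^0$ of law $\mu$, and turn it into $\omega^0$ of law $\nu$ by Lemma
\ref{coupling}, with $s=\infty$ and the cells of level $0$. For $i=1,\dots,k$, run the dynamics for
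a time $s_i$ from both $\zeta^{i-1}$ and $\omega^{i-1}$, with the same fresh clocks and coins. The
first gives $\zeta^i$. The second gives a sample of $\nu P_{s_i}$, which we turn into $\omega^i$ of
law $\nu$ using the cells of level $i$. Finally run the dynamics for a time $s_{k+1}$ from
$\zeta^k$ and $\omega^k$ in the same way, and call the results $\zeta$ and $\omega$.

Then $\zeta$ and the $\zeta^i$ have law $\mu$, and $\omega=\zeta$ outside the marked cells. Since
$s_{k+1}I(\nu)\le t^{-\eps}$, the law of $\omega$ is within $o(1)$ of $\nu$ in total variation. At
level $i$ we have $\sum_j\E h_j^2\le8H_i$. Let $\cF_i$ be generated by all operations up to the
completion of $\omega^i$. Given $\cF_i$, the law of $\zeta$ is a product measure: it is obtained by
running the dynamics from $\zeta^i$ for a time $s_{i+1}+\dots+s_{k+1}$.

\medskip
{\bf Step 2. Crowded squares and holes.} For $0\le i\le k$ and $w=2^lr_iM\le Cn$, $l\ge0$, group
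the cells of level $i$ into squares $S$ of side $w$, and put $\theta=(w/(r_iM))^\alpha\ge1$. Call
$S$ \emph{crowded} if it contains more than $k_0\theta$ marked cells of level $i$, where
$k_0=5/\delta^2$.

Let $N_S$ be the number of these marked cells and $\Sigma_S$ the sum of the $h_j$ over $S$. The
usual exponential supermartingale gives $\E[M^{N_S}e^{-M\Sigma_S}]\le1$, whence
$$\P\left(N_S>k_0\theta,\ \Sigma_S\le\theta/M\right)\le(eM^{-k_0})^\theta\le e\,t^{-5}.$$
Also $\Sigma_S^2\le(w/r_i)^2\sum_{b_j\subset S}h_j^2$. For given $i$ and $w$, the expected number of
squares with $\Sigma_S>\theta/M$ is therefore at most $8M^5H_i(r_i/w)^{2\alpha-2}$. There are at
most $t^3$ squares in all, and $2\alpha-2=\frac12-2\delta<\beta$. Summing over all levels and
sides,
\begin{equation}\label{crowded}
\begin{split}
M^k\sum_S\P(S\text{ is crowded})\Big(\frac{w_S}n\Big)^\beta
&\le CM^{k+5}\Big(t^{-2}+\sum_{i=0}^kH_i\Big(\frac{r_i}n\Big)^{\frac12-2\delta}\Big)\\
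&\le Ct^{5\delta-\eps}=o(1).
\end{split}
\end{equation}
We used $M^{k+5}\le Ct^\delta$ and
$(r_i/n)^{\frac12-2\delta}\le Ct^{-\frac23+\frac23i\delta+4\delta}$.

Now take $U$ as in \eqref{poly} and numbers $U_j\in[0,r_j]$. They play no role in what precedes and
will be chosen in Step 4. Set $\Pi=\Pi_0+U$ and translate all test events by $U$. A \emph{hole of
level} $j$ is the $U_j$-neighbourhood of a marked cell of level $j$ which lies in no crowded square
of that level. These holes satisfy the sparsity condition of Proposition \ref{dilute} with $r=2r_j$
and $k_1=Ck_0$. Let $\cD_i$ be the union of the holes of levels $\le i$, and $\cD_{-1}=\emptyset$.
The set $\cD_i$ is $\cF_i$-measurable.

\medskip
{\bf Step 3. The holes are invisible.} For a test event $g$ define
\begin{align*}
d_i(g)&=\left|\E[g(\zeta)\,|\,\cF_i]-\mu(g)\right|,\\
e_i^-(g)&=\P\left(g(\zeta\vee\cD_{i-1})\ne g(\zeta)\,|\,\cF_i\right),\\
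e_i(g)&=\P\left(g(\zeta\vee\cD_i)\ne g(\zeta)\,|\,\cF_i\right).
\end{align*}
Write $d_i[r]$, $e_i^-[r]$, $e_i[r]$ for the maxima over the test events of scale $\ge r$. We claim
that for $0\le i\le k$, uniformly in $U$ and the $U_j$,
\begin{equation}\label{invisible}
d_i[r_i/M]\to0,\qquad e_i^-[r_i]\to0,\qquad e_i[r_iM]\to0\qquad\text{in probability.}
\end{equation}
At most $t^3$ test events are involved. Fix $p=16/(\kappa\delta^2)$. By Markov's inequality, if
$t^3$ random variables have $\L^p$ norms at most $C_pM^{-\kappa/2}$, then with probability $1-o(1)$
they are all at most $M^{-\kappa/4}$ in absolute value.

For the first limit take $\xi=\zeta^i$ and $\cD=\emptyset$ in Proposition \ref{mom}. Condition
\eqref{hyp} holds with exponent $2$ and $r=r_i/M^3$. Indeed its first part follows from \eqref{K2}
and \eqref{scales}, and the other two from \eqref{K1} and $\|P_sg\|_2^2\le\mu(g)$. Hence
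$\E d_i(g)\le CM^{-\kappa/2}\le\delta_0^p$ at scales $\ge r_i/M^2$. We may then apply the
proposition again, with exponent $p$ and $r=r_i/M^2$. It gives
$\|d_i(g)\|_p\le C_pM^{-\kappa/2}$ at scales $\ge r_i/M$, and the first limit follows.

The other two limits are proved by induction on $i$. We have $e_0^-=0$. For $i\ge1$, condition on
$\cF_{i-1}$. Then $\xi=\zeta^i$ has independent coordinates, $\cD=\cD_{i-1}$ is fixed, and
$\E[e_i^-(g)\,|\,\cF_{i-1}]=e_{i-1}(g)$. For both measures $\bP$ of Proposition \ref{mom}, and all
$g$ of scale $\ge r_i/M\ge r_{i-1}M$,
$$\E\big[\,|\bP(g)-\mu(g)|\ \big|\ \cF_{i-1}\big]\le
\E\big[d_i[r_i/M]\ \big|\ \cF_{i-1}\big]+e_{i-1}[r_{i-1}M].$$
The right hand side is at most $\delta_0^p$ with probability $1-o(1)$. On this event the
conditional $\L^p$ norm of $e_i^-(g)-e_{i-1}(g)$ is at most $C_pM^{-\kappa/2}$ at scales $\ge r_i$.
Thus $e_i^-[r_i]\to0$.

Finally, for any $i\ge0$, $d_i[r_i]+e_i^-[r_i]\le\delta_0$ with probability $1-o(1)$. Proposition
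\ref{dilute} then applies to the law of $\zeta\vee\cD_{i-1}$ given $\cF_i$ and to the holes of
level $i$. It yields $e_i[r_iM]\le e_i^-[r_i]+CM^{-\kappa/2}\log t$. This proves
\eqref{invisible}.

We record two consequences. First,
\begin{equation}\label{closed}
\P\left(\zeta\vee\cD_k\in\sC(\Pi)\right)\ge\mu(\sC(\Pi_0))-o(1).
\end{equation}
Next, let $\Gamma_j\in\cF_j$ be the event that
$\P(\zeta\vee\cD_j\in\sY(A)\,|\,\cF_j)\le K^{-\beta}$ for all test annuli of scale $\ge r_jM$. By
\eqref{K1}, $\Gamma=\bigcap_j\Gamma_j$ has probability $1-o(1)$.

\medskip
{\bf Step 4. An extremal crossing misses the crowded squares.} On the event in \eqref{closed}, let
$\gamma$ be the closed crossing of $\Pi$ in $\zeta\vee\cD_k$ which is nearest to a fixed unmarked
arc. It is a simple path, and each of its sites lies on this arc or has a neighbour joined to the
arc by an open path. So there are three arms around each point of $\gamma$, up to $\partial\Pi$.

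Fix a square $S$ of Step 2 meeting $\Pi$, with level $i$, side $w$ and centre $x$. For $i<j\le k$
let $v_j$ be the distance from $x$ to the lines which carry the sides of the $U_j$-neighbourhoods
of all cells of level $j$. Let $v=\max(1,{\rm dist}(x,\partial\Pi))$. Call a scale $\ell\in[w,m_*]$
\emph{free} if $2K\ell<v$ and
$$\ell\notin\big[v_j/(2K),\ r_jM\big)\qquad\text{for all } i<j\le k .$$
For a free scale let $A_\ell\subset B(x,2K\ell)$ be the standard annulus centred nearest to $x$.
These annuli are disjoint. Let $j(\ell)\ge i$ be the largest $j\le k$ with $r_jM\le\ell$.

Suppose that $\gamma$ meets $S$. Then $\zeta\vee\cD_k\in\sY(A_\ell)$. For $j>j(\ell)$ we have
$2K\ell<v_j$, so a hole of level $j$ either contains $B(x,2K\ell)$ or misses it. The first case is
impossible, because $\gamma$ is closed. Hence
$$\zeta\vee\cD_{j(\ell)}\in\sY(A_\ell)\qquad\text{for all free }\ell .$$
Let $n_j$ be the number of free scales with $j(\ell)=j$. Let $E_j$ be the intersection of
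$\Gamma_j$ with the corresponding $n_j$ events. Given $\cF_j$, the sets $\cD_i,\dots,\cD_j$ are
known and $\zeta$ has a product law, so that
$$\P(E_i\cap\dots\cap E_j\,|\,\cF_j)\le K^{-\beta n_j}\,\P(E_i\cap\dots\cap E_{j-1}\,|\,\cF_j).$$
Use this for $j=k,\dots,i$ and count the free scales. We obtain
\begin{equation}\label{hit}
\P(\Gamma,\ \gamma\text{ meets }S\,|\,\cF_i)\le
C\Big(\frac wn\Big)^\beta\Big(\frac nv\Big)^\beta\prod_{j=i+1}^k\Big(\frac{r_jM}{v_j}\Big)^\beta .
\end{equation}

Average the right hand side over independent uniform choices of $U$ and the $U_j$. The proportion of
choices with $v_j\le yr_j$, or with $v\le yn$, is at most $Cy$. Since $\beta<1$, the average is at
most $CM^k(w/n)^\beta$. The event that $S$ is crowded belongs to $\cF_i$ and does not depend on
these choices. By \eqref{crowded} and \eqref{hit}, there is therefore a choice for which
$$\P(\Gamma,\ \gamma\text{ meets a crowded square})=o(1).$$

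If $\gamma$ meets no crowded square it avoids all marked cells, so it is closed in $\omega$ as
well. By \eqref{poly} and \eqref{closed},
$$\P(V_n(\omega)=0)\ge1-\mu(V_n)-a/2-o(1).$$
As the law of $\omega$ is within $o(1)$ of $\nu$, the theorem is proved. \qed

\begin{remark}
Two arm exponents were used. The four-arm exponent sets the price $N^{2(5/4)-2}=N^{1/2}$ of a
crowded square whose side is $N$ cells, and $N=t^{4/3}$ gives $t^{2/3}$. The three-arm exponent
only has to exceed $1/2$, so that many small crowded squares are no cheaper than one large one.
\end{remark}

\section{\bf A sub-exponential lower bound}\label{lower}

We now prove the first inequality in \eqref{tail}. Small blocks hardly move during $[0,T]$, and we
slightly favour those containing a circuit which stays open. Their effect is compared with an
increase of the density, in the manner of Aizenman and Grimmett \cite{AG}.

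Let $0<\delta<\min(1,\eps)/6$. The constants $\eta$ (small) and $\rho_0=\lceil10/\eta\rceil$ will be
fixed in Step 1. Put
$$\rho=\max\left(\rho_0,\lceil nt^{-4/3-\delta}\rceil\right),\qquad\ell=\lceil nt^{-\delta}\rceil.$$
By (P1) and $T\le1$ we have $T\le C\tau(\rho)$ and $\ell/\rho\to\infty$. Cut the lattice into square
blocks $b$ of side $\rho$. Let $b_1\subset b_2\subset b_3$ be obtained from $b$ by removing margins
of widths $3\eta\rho$, $2\eta\rho$ and $\eta\rho$. We call $b_1$ the core. The event $V_n=1$ is
implied by long open crossings of a bounded number of rectangles, which are unions of blocks and
have sides of order $n$. Let $g$ be one of these crossing events.

\medskip
{\bf Step 1. Raising the density on the cores.} Take $\lambda$ from (P4), for a small absolute
constant $\eps_0$, and put
$$p_+=\tfrac12+\lambda\tau(\ell),\qquad p_-=\tfrac12e^{-\tau(\ell)/2}.$$
Let $\bP_-$ have density $p_-$. Let $\widehat\bP$ have density $p_+$ on the cores and $p_-$
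elsewhere. We claim that for small $\eta$, every $2\ell\times\ell$ rectangle $R$ is crossed in the
long direction with $\widehat\bP$-probability at least $1-3\eps_0$.

Let $R'$ be $R$ without a margin of width $\eta'\ell$. Start from density $p_+$, and lower it to
$p_-$ on the sites of $R'$ outside the cores. By Russo's formula and (P3), the crossing probability
drops by at most
$$C(\lambda)\,\tau(\ell)\,\eta\ell^2\,\alpha_4(\eta'\ell)\le C(\lambda,\eta')\,\eta .$$
The resulting measure agrees with $\widehat\bP$ on $R'$. By continuity of crossings, if $\eta'$ is
small in terms of $\lambda$, the crossing events of $R$ and $R'$ differ with probability at most
$\eps_0/2$ under both measures. Fixing $\eta'$ and then $\eta$ proves the claim. For $\eps_0$ small
enough, the usual Peierls argument for finitely dependent percolation now gives
\begin{equation}\label{peierls}
\widehat\bP(g)\ge1-Ce^{-cn/\ell}.
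\end{equation}

\medskip
{\bf Step 2. Opening a few blocks does as well.} Let $\bP_h$ be obtained from $\bP_-$ by opening
each $b_3$ entirely, independently with probability $h$. We claim that
\begin{equation}\label{enh}
\bP_h(g)\ge\widehat\bP(g)\qquad\text{for } h=C_2\,\tau(\ell)/\tau(\rho),
\end{equation}
if $C_2$ is a large enough constant. Note that $h\to0$.

Both laws are products over blocks. It is thus enough to compare them in one set $b_3$, with the
configuration outside fixed. We may assume that $b_3$ is pivotal. Opening it with probability $h$
then increases the probability of $g$ by $h\,\bP_-(g=0)$.

Let $F$ be the event that $g=0$ once $b_2$ is closed. A pivotal site of the core has four
alternating arms to distance $\eta\rho/2$, inside $b_2$, and forces $F$, which does not depend on
$b_2$. By Russo's formula and (P3), raising the density on the core increases the probability of
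$g$ by at most
$$C(p_+-p_-)\rho^2\alpha_4(\rho)\,\bP_-(F)\le C\,\frac{\tau(\ell)}{\tau(\rho)}\,\bP_-(F).$$
If $F$ holds and a closed circuit in $b_3\setminus b_2$ surrounds $b_2$, then $g=0$. So
$\bP_-(F)\le C\,\bP_-(g=0)$ by RSW and Harris' inequality. This proves \eqref{enh}.

\medskip
{\bf Step 3. The change of measure.} For a time interval $\Theta$, let $X^\Theta$ be the
configuration of the sites which are open throughout $\Theta$. It is a Bernoulli configuration with
density $\frac12e^{-|\Theta|/2}$. Let $\Phi_b$ be the event that $X^{[0,T]}$ contains an open
circuit in $b\setminus b_3$ surrounding $b_3$. Since $T\le C\tau(\rho)$ and $T\le1$, (P3) gives
$\varphi:=\P_\mu(\Phi_b)\ge c$. Define
$$\frac{d\Q}{d\P_\mu}=\prod_b\left(1-h+\frac h\varphi\,{\bf 1}_{\Phi_b}\right),$$
the product running over the $O((n/\rho)^2)$ blocks of our rectangles. Under $\Q$, the blocks are
selected independently with probability $h$, and each selected block is conditioned on $\Phi_b$.

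Let $\Theta\subset[0,T]$ have length at most $\tau(\ell)$. The conditional law of $X^\Theta$ given
$X^{[0,T]}$ is increasing in $X^{[0,T]}$. By Harris' inequality, given the selected blocks, the law
of $X^\Theta$ dominates $\bP_-$. Moreover, opening $b_3$ in the selected blocks does not change
$g(X^\Theta)$, since a crossing can follow the circuits instead. By \eqref{peierls} and
\eqref{enh},
$$\Q\left(g(X^\Theta)=0\right)\le1-\bP_h(g)\le Ce^{-ct^\delta}.$$
At most $Ct$ such intervals cover $[0,T]$. For large $t$, the quad is thus crossed throughout
$[0,T]$ with $\Q$-probability at least $1/2$. By Cauchy-Schwarz,
$$\frac14\le G_n(t)\,\E_\mu\Big[\Big(\frac{d\Q}{d\P_\mu}\Big)^2\Big]\le
G_n(t)\exp\left(Ch^2(n/\rho)^2\right).$$
Finally (P1) gives $h\le C(\rho/\ell)^{3/4-\delta}$, so that
$$h^2(n/\rho)^2\le C(n/\rho)^{\frac12+2\delta}(n/\ell)^{\frac32}\le Ct^{\frac23+5\delta}.$$
This completes the proof of Theorem \ref{main}. \qed

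\section{\bf About longer times}\label{long}

{\bf A.}\quad When $T\ge1$ the entropy is no longer needed, and \eqref{wu} can be used as it stands.

\begin{proposition}
Let $\eps>0$. For $n$ large enough and all $T\ge1$,
$$\exp\left(-Tn^{1/2+\eps}\right)\le\P_\mu\left(V_n(X_s)=1\ \text{ for all } s\le T\right)\le
\exp\left(-Tn^{1/2-\eps}\right).$$
\end{proposition}

\begin{proof}
Choose $a>0$ with $\mu(V_n)\le1-2a$ for large $n$. Apply Theorem \ref{FI} with
$t=1/\tau(n)=n^{3/4+o(1)}$, and put $J=t^{2/3-\eps}$. The log-Sobolev inequality $H\le2I$ of
\cite{Gr} gives $J_1\le3I$. For $W=\frac J{3a}(V_n-\mu(V_n))$ we deduce $\Lambda(W)\le J/3$, while
$W\ge2J/3$ on $\{V_n=1\}$. By \eqref{wu} the probability is at most $e^{-TJ/3}$.

By the spectral theorem for the killed semi-group, the probability equals
$\int e^{-Ty}\sigma(dy)$ for a positive measure $\sigma$ of mass at most $1$. By Jensen's inequality
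it is at least the $T$-th power of its value at $T=1$, which is bounded below in \eqref{tail}.
\end{proof}

In particular the lowest Dirichlet eigenvalue of $-L$ on the crossing event is $n^{1/2+o(1)}$,
whereas the test function $V_n$ only gives the upper bound $n^{3/4+o(1)}$.

\medskip
{\bf B.}\quad We have identified the exponent of $-\log G_n(t)$, not its order up to constants:
both proofs lose a factor $t^{o(1)}$. They also rely on the values of the arm exponents, so we make
no claim for bond percolation on the square lattice.

\end{document}
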